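\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{{\bf g}}\newcommand{\h}{{\bf h}}\newcommand{\K}{{\bf K}}
\newcommand{\e}{{\bf e}}\newcommand{\m}{{\bf m}}
\newcommand{\bu}{{\bf u}}\newcommand{\bv}{{\bf v}}\newcommand{\bd}{{\bf d}}
\newcommand{\pa}{\partial}\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The Vacuum Einstein Equations are Well-Posed Below $H^2$}
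\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karp solved the vacuum Einstein equations for asymptotically flat data in the weighted Sobolev spaces $H_{s+1,\delta}\times H_{s,\delta+1}$ with $s>\frac32$. The lowest regularity reached so far for general data is $s=1$, in the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel, who conjectured that it cannot be lowered.

We prove existence and continuous dependence in Karp's spaces for all $s>2-\frac{\sqrt5}{2}=0.88\ldots$. The metric thus has fewer than two derivatives in $L^2$. The data may be large and need not be maximal. We use a gauge in which every mode other than the two polarizations of gravitational waves is damped.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for the vacuum Einstein equations
\begin{equation}\label{eve}
{\bf R}_{\mu\nu}(\g)=0\qquad\text{on }[0,T]\times\R^3 .
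\end{equation}
One is given a Riemannian metric $\h$ and a symmetric tensor $\K$ on $\R^3$, and requires at $t=0$ that
\begin{equation}\label{data}
\g_{00}=-1,\qquad \g_{0a}=0,\qquad \g_{ab}=\h_{ab},\qquad \pa_t\g_{ab}=-2\K_{ab}\qquad(a,b=1,2,3).
\end{equation}
The pair $(\h,\K)$ has to solve the constraint equations
\begin{equation}\label{constr}
R(\h)-|\K|_\h^2+(\tr_\h\K)^2=0,\qquad \operatorname{div}_\h\K-d\tr_\h\K=0 .
\end{equation}
We count derivatives as in \cite{Karp}, so that locally $(\h,\K)\in H^{s+1}\times H^s$. Square integrable curvature then corresponds to $s=1$, and the scaling exponent is $s=\frac12$. The Euclidean and Minkowski metrics are $\e$ and $\m$.

\subsection{Earlier results on the evolution equations}

In the harmonic gauge of Choquet-Bruhat \cite{CB}, energy estimates solve the problem for $s>\frac32$ \cite{HKM}. Klainerman and Rodnianski \cite{KR} and Smith and Tataru \cite{ST} gained half a derivative.

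\medskip\noindent{\bf Theorem A.} {\it In the harmonic gauge there is a local solution in $H^{s+1}\times H^s$ for every $s>1$.}

\medskip\noindent
Ettinger and Lindblad \cite{EL} showed that in this gauge the statement is false for $s=1$. That exponent was reached in another gauge by Klainerman, Rodnianski and Szeftel \cite{KRS}.

\medskip\noindent{\bf Theorem B.} {\it The time of existence of a classical, asymptotically flat, maximally foliated solution is bounded below in terms of $\|{\rm Ric}(\h)\|_{L^2}$, $\|\nabla\K\|_{L^2}$ and the volume radius of $\h$.}

\medskip\noindent
They observe that $L^2$ curvature is needed to control null hypersurfaces. They conjecture \cite[Section 1.2]{KRS} that there is no well-posedness for general data with $s<1$. The rougher solutions that we know of have a symmetry or extra regularity in some directions, like the impulsive waves of \cite{LR}.

\subsection{The constraint equations and weighted spaces}

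Asymptotically flat solutions of (\ref{constr}) are constructed in the following spaces of Triebel \cite{Tr}.

\begin{defn}[$H_{s,\delta}$ spaces]
Let $\{\psi_j\}_{j\ge0}$ be a smooth dyadic partition of unity on $\R^3$, with $\psi_j$ supported where $\jx\sim2^j$. For $s\ge0$ and $\delta\in\R$, put
\[
\|f\|_{H_{s,\delta}}^2=\sum_j2^{(3+2\delta)j}\|(\psi_jf)(2^j\cdot)\|_{H^s}^2 .
\]
\end{defn}

For $-\frac32<\delta<-\frac12$, Maxwell \cite{Max} produced solutions of (\ref{constr}) with
\[
(\h-\e,\K)\in\cY:=H_{s+1,\delta}\times H_{s,\delta+1}
\]
for every $s>\frac12$. Karp \cite{Karp} showed that the evolution can be solved in the same spaces.

\medskip\noindent{\bf Theorem C.} {\it If $s>\frac32$ and $-\frac32<\delta<-\frac12$, a solution of (\ref{constr}) in $\cY$ has a development in the harmonic gauge with $(\g-\m,\pa_t\g)\in C([0,T],\cY)$.}

\subsection{The main result}

In view of \cite{EL} we change the gauge. Let $\Lambda$ be a Fourier multiplier in $x$ whose symbol is smooth and radial, vanishes for $|\xi|\le1$, and equals $|\xi|$ for $|\xi|\ge2$. We impose
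\begin{equation}\label{gauge}
\pa_\mu\g^{\mu\nu}+\Lambda\g^{0\nu}=0 .
\end{equation}
In this gauge (\ref{eve}) is replaced by the reduced system (\ref{red}) below. We call data \emph{smooth} if all their derivatives belong to $\cY$.

\begin{thm}[Main result]\label{main}
Let $s>2-\frac{\sqrt5}2$ and $\delta>-\frac32$. Let $(\h,\K)$ solve (\ref{constr}), with $\h\ge c\,\e$ for some $c>0$ and $\|(\h-\e,\K)\|_\cY\le R$. There are $T,C>0$, depending only on $s,\delta,c,R$, such that the following holds.
\begin{itemize}
\item[(i)] There is a Lorentzian metric $\g$ on $[0,T]\times\R^3$, with spacelike slices $t={\rm const}$, which satisfies (\ref{eve}), (\ref{data}) and (\ref{gauge}). Moreover
\[
(\g-\m,\pa_t\g)\in C([0,T],\cY),\qquad \sup_t\|(\g-\m,\pa_t\g)\|_\cY\le C\|(\h-\e,\K)\|_\cY .
\]
\item[(ii)] The map $(\h-\e,\K)\mapsto(\g-\m,\pa_t\g)$ is continuous from $\cY$ to $C([0,T],\cY)$. For smooth data $\g$ is the classical solution. In general $\g$ is a limit of smooth solutions of (\ref{red}), and every sequence of smooth solutions whose data converge in $\cY$ to those of $\g$ has this limit.
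\end{itemize}
\end{thm}

Theorem \ref{main} lowers the exponent of Theorem C from $\frac32$ to $0.88\ldots$, past those of Theorems A and B. It disproves the conjecture of \cite{KRS} mentioned above. It makes no claim about the regularity of null hypersurfaces, which the proof does not use.

\begin{rem}[Uniqueness]
Uniqueness is asserted in the sense of (ii). We do not prove it among all weak solutions of class $C([0,T],\cY)$.
\end{rem}

\begin{rem}[The exponent]
One would like to reach every $s>\frac12$. We have neither a proof nor a counterexample for $\frac12<s\le2-\frac{\sqrt5}2$. Our exponent results from the loss in the Strichartz estimate, and we do not expect it to be sharp.
\end{rem}

The closest earlier work concerns timelike minimal surfaces. Ai, Ifrim and Tataru \cite{AIT} went below the exponent of \cite{ST} for that equation by combining normal forms with Strichartz estimates that lose derivatives, and we adopt this strategy. Moschidis and Rodnianski \cite{MR} went further with gauge conditions of first order parabolic type. Our reduced system also draws on the damped gauges and the constraint damping of numerical relativity \cite{LS,GMCH}, and on the separation of physical from unphysical modes in \cite{KoR}.

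For the Einstein equations the normal form is singular in the angle between the interacting waves. We therefore need to know that a wave of very high frequency keeps its direction on a metric that is not Lipschitz. We show that its momentum has finite $p$-variation in time for some $p<2$. The proof is a bootstrap, because the time derivative of the momentum is itself a null form.

Section \ref{s2} lists the facts on $H_{s,\delta}$ that we need. Section \ref{s3} introduces the reduced system and its null condition. Bilinear estimates are proved in Section \ref{s4} and energy estimates in Section \ref{s5}. Section \ref{s6} solves the reduced system, and Section \ref{s7} proves Theorem \ref{main}.

\section{Weighted Sobolev spaces of fractional order}\label{s2}

For an integer $k$, the norm of $H_{k,\delta}$ is equivalent to $\sum_{|\gamma|\le k}\|\jx^{\delta+|\gamma|}\pa^\gamma f\|_{L^2}$, and the fractional spaces are the complex interpolation spaces between these \cite{Tr}. Let $s>\frac12$ and $\delta>-\frac32$. By \cite[Proposition 2.1]{Karp}, $H_{s+1,\delta}$ is an algebra of bounded functions, it is stable under smooth maps fixing $0$, and it acts by multiplication on $H_{s,\delta+1}$.

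Fix a multiplier $P$ whose symbol is smooth, even, supported in $|\xi|\le1$ and equal to $1$ near $0$. Then $\Lambda P=0$.

\begin{lem}[High and low frequencies]\label{wt}
Let $\sigma\ge0$ and $\delta\in\R$.
\begin{itemize}
\item[(a)] $\|f\|_{H_{\sigma,\delta}}\lesssim\|\jx^{\delta+\sigma}f\|_{H^\sigma}$ and $\|\jx^{\delta+\sigma}(1-P)f\|_{H^\sigma}\lesssim\|f\|_{H_{\sigma,\delta}}$.
\item[(b)] Convolution with a Schwartz function maps $H_{\sigma,\delta}$ to itself, and $H_{\sigma,\delta+1}$ to $H_{\sigma+1,\delta}$.
\end{itemize}
\end{lem}

\begin{proof}
The spaces $\jx^{-\delta-\sigma}H^\sigma$ also form an interpolation scale, so we may take $\sigma=k$ an integer. The first inequality is then evident. For the second, write $1-P=\sum_{|\gamma|=k}m_\gamma(D)\pa^\gamma$ with smooth symbols $m_\gamma$ of order $-k$. Part (b) holds because such convolutions are bounded on $L^2$ with polynomial weights, and one derivative may be put on the kernel.
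\end{proof}

\section{The reduced equations as a first order system}\label{s3}

The unknown is the inverse metric $u=(\g^{\mu\nu})$. It takes values in the open set $\mathcal O$ of Lorentzian forms with $u^{00}<0$. Put $\hat\pa_0=\pa_t+\Lambda$ and $\hat\pa_a=\pa_a$, so that (\ref{gauge}) says that $\cC^\nu:=\hat\pa_\mu u^{\mu\nu}$ vanishes. With $G$ the Einstein tensor, the \emph{reduced system} is
\begin{equation}\label{red}
2G^{\mu\nu}+u^{\mu\sigma}\hat\pa_\sigma\cC^\nu+u^{\nu\sigma}\hat\pa_\sigma\cC^\mu=0 .
\end{equation}

Linearize (\ref{red}) at a constant $u$, and apply the result to $he^{zt+i\xi\cdot x}$ with $|\xi|\ge2$. Put $\zeta=(z,i\xi)$, $\hat\zeta=(z+|\xi|,i\xi)$ and $X\odot Y=X\otimes Y+Y\otimes X$, and use $u$ for all contractions. We obtain the symbol
\[
\mathcal Ph=\mathcal Rh-\tfrac12(\tr\mathcal Rh)u+\hat\zeta\odot(h\hat\zeta),\qquad
\mathcal Rh=\zeta^2h-\zeta\odot\big(h\zeta-\tfrac12(\tr h)\zeta\big).
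\]
The roots of $\zeta^2=0$ are $z=i\tau_\pm(u,\xi)$, where $\tau_\pm=\bar\tau\pm|\xi|_u$, the function $\bar\tau$ is real and linear in $\xi$, and $|\cdot|_u$ is a Euclidean norm. We have
\begin{equation}\label{damp}
\zeta\cdot\hat\zeta=u^{00}\big((z-i\bar\tau)^2+|\xi|(z-i\bar\tau)+|\xi|_u^2\big).
\end{equation}
The roots of (\ref{damp}) satisfy $\operatorname{Re}z\le-c|\xi|$, locally uniformly in $u$. Let
\[
E(u,\xi)=\{h:\ h^{0\nu}=0,\ h^{a\nu}\xi_a=0,\ \tr h=0\}.
\]
This is a two dimensional space of symmetric tensors on which the metric is positive definite. Let $\pi(u,\xi)$ be the orthogonal projection onto it.

\begin{lem}[The symbol]\label{symb}
$\mathcal P$ preserves $E$ and $E^\perp$. It equals $\zeta^2$ on $E$, and it is invertible on $E^\perp$ unless $\zeta\cdot\hat\zeta=0$. The coefficient ${\bf M}(u)$ of $z^2$ in $\mathcal P$ is invertible, and $\pi{\bf M}=u^{00}\pi$.
\end{lem}

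\begin{proof}
The action on $E$ is read off from the formula. As $\mathcal P$ is symmetric, it preserves $E^\perp$, and $\pi{\bf M}=u^{00}\pi$.

Suppose $\mathcal Ph=0$ and $\zeta\cdot\hat\zeta\ne0$, and put $Y=h\hat\zeta$. The linearized Einstein tensor is divergence free, so contraction with $\zeta$ gives
\begin{equation}\label{Y}
(\zeta\cdot\hat\zeta)Y+(\zeta\cdot Y)\hat\zeta=0 .
\end{equation}
Contracting again gives $\zeta\cdot Y=0$. Hence $Y=0$ and $\mathcal Rh=0$.

If $\zeta^2\neq0$, then $h=\zeta\odot X$ for some $X$. The equation $h\hat\zeta=0$ is then (\ref{Y}) with $\zeta$ and $\hat\zeta$ exchanged, so $X=0$. If $\zeta^2=0$, then $h\zeta=\frac12(\tr h)\zeta$. Contraction with $\hat\zeta$ gives $\tr h=0$, so $h\zeta=h\hat\zeta=0$ and $h\in E$. The first case, with $\zeta=\hat\zeta=dt$, shows that $\bf M$ is invertible.
\end{proof}

Consequently (\ref{red}) is equivalent to
\begin{equation}\label{N}
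\pa_t^2u=\cN(u):={\bf a}(u)\bd^2u+{\bf b}(u)(\pa u,\pa u).
\end{equation}
Here $\pa=\pa_{t,x}$, and $\bd^2$ lists the products of two of $\pa_t,\pa_a,\Lambda$, except $\pa_t^2$. For $|\xi|\sim\lambda$ large, the linearization at a constant $u$ is a first order system for $(\lambda v,\pa_tv)$, with a matrix symbol $A(u,\xi)$ of size $\lambda$. By Lemma \ref{symb} there are smooth spectral projections with
\begin{equation}\label{proj}
\Pi_++\Pi_-+\Pi_0=1,\qquad \Pi_\pm A=i\tau_\pm\Pi_\pm .
\end{equation}
The range of $\Pi_\pm$ is $\{(\lambda h,i\tau_\pm h):h\in E\}$, and $\Pi_\pm(0,y)$ depends only on $\pi y$. On the range of $\Pi_0$, the spectrum of $A$ lies in $\operatorname{Re}z\le-c\lambda$.

For signs $\iota_1,\iota_2,\iota_3$ and nonzero $\xi,\eta,\xi+\eta$, put
\[
\Omega=\tau_{\iota_1}(\xi)+\tau_{\iota_2}(\eta)-\tau_{\iota_3}(\xi+\eta)=\iota_1|\xi|_u+\iota_2|\eta|_u-\iota_3|\xi+\eta|_u .
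\]
The zero set of $\Omega$ does not depend on $u$ and consists of collinear pairs. A function of $(u,\xi,\eta)$ is \emph{null} if it vanishes on this set together with its gradient in $(\xi,\eta)$. In particular $\Omega$ is null.

\begin{lem}[Null condition]\label{null}
Let $u$ be constant and $|\xi|,|\eta|,|\xi+\eta|\ge2$. Let $v_1,v_2$ be plane waves with the space-time frequencies $\zeta_1=(\tau_{\iota_1}(\xi),\xi)$, $\zeta_2=(\tau_{\iota_2}(\eta),\eta)$ and with smoothly varying amplitudes $h_1\in E(u,\xi)$, $h_2\in E(u,\eta)$. Then the amplitude of $\pi(u,\xi+\eta)\cN''(u)(v_1,v_2)$ is null. So are $\pa_u\tau_\pm(u,\eta)h_1$ and $\pa_u\tau_\pm(u,\xi+\eta)h_1$.
\end{lem}

\begin{proof}
The waves solve the linearized system. They also satisfy $\cC=0$, and $\cC$ is linear in $u$. Hence $-u^{00}\pi\cN''(v_1,v_2)=2\pi G''(v_1,v_2)$.

Pair this with $h_3\in E(u,\xi+\eta)$. The result is a sum of complete contractions of $h_1,h_2,h_3$ with two covectors taken from $\zeta_1,\zeta_2$. If the covectors are contracted with each other, we use that $\zeta_1^2=\zeta_2^2=0$ and that $2\zeta_1\cdot\zeta_2=(\zeta_1+\zeta_2)^2$ is divisible by $\Omega$. Otherwise each covector is contracted with some $h_j$. It may then be replaced by the component of its spatial part orthogonal to the frequency of $h_j$. Both components vanish on collinear pairs, so the product is null.

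Finally, $\pa_u\tau_\pm(u,\eta)h_1$ is a smooth multiple of $h_1^{ab}\eta_a\eta_b$, to which the same argument applies, and likewise with $\xi+\eta$.
\end{proof}

\section{Bilinear estimates}\label{s4}

\subsection{Notation}

Fix $\alpha\le s-\frac12$ with $\frac{3-\sqrt5}2<\alpha<\frac12$. Since $\alpha(3-\alpha)>1$, we can choose $\kappa<\alpha$, and then $p$, so that
\begin{equation}\label{expo}
\alpha+\kappa>\frac2{3-\kappa},\qquad 1+\frac\kappa\alpha<p<2 .
\end{equation}
Put $\beta=1-\kappa$. We write $\epsilon$ for positive constants that depend only on these exponents. The symbol $\|\cdot\|$ is the norm of $L^2(\R^3)$, or of operators on it. Mixed norms such as $L^1L^2$ are taken on $[0,T]\times\R^3$ with $T\le1$. In Sections \ref{s4} and \ref{s5}, $\lambda,\mu,\nu$ are dyadic numbers. $P_\lambda$ ($\lambda\ge1$) is a Littlewood--Paley partition with even symbols $\chi_\lambda$, and $S_\mu$ is a smooth even cutoff to $|\xi|\le\mu/100$.

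In this section $u$ is smooth with bounded derivatives and takes values in a compact set $\cK\subset\mathcal O$. We assume that
\begin{equation}\label{bg}
\|u\|_{L^\infty C^\alpha}+\|\cB\|_{L^2(0,T)}\lesssim1,\qquad \cB(t):=1+\|u(t)\|_{C^\beta}+\|\pa_tu(t)\|_{C^{-\kappa}} .
\end{equation}
Functions of $u$ are cut off outside a neighborhood of $\cK$. Since $\kappa<\alpha$, for smooth $F$ we have
\begin{equation}\label{coef}
\begin{gathered}
\|(1-S_\mu)F(u)\|_{L^\infty}+\mu^{-1}\|\pa S_\mu F(u)\|_{L^\infty}\lesssim\cB\mu^{-\beta},\\
\|S_\mu\pa_tF(u)-F'(u)S_\mu\pa_tu\|_{L^\infty}\lesssim\cB\mu^{\kappa-\alpha}.
\end{gathered}
\end{equation}

By Fourier series, a symbol $a(u,\xi)$ which is supported in $|\xi|\sim\lambda$ and smooth at that scale is a rapidly convergent sum of products $F(u)a_0(\xi)$. We obtain $a(u,D)$ by replacing these with $F(u(t,x))a_0(D)$, and $T_a$ by replacing them with $(S_\lambda F(u))a_0(D)$. We will often replace $F(u)$ by $S_\mu F(u)$, or move it across a convolution whose kernel has width at most $1/\mu$. The error is $O(\cB\mu^{-\beta})$ times the bound given by the absolute values of the kernels. We call this \emph{freezing}.

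Let $H_\pm(t)$ be the self-adjoint part of $\sum_{\lambda\ge2}T_{\tau_\pm\chi_\lambda}$. Put $\cD_\pm=\pa_t-iH_\pm$, and let $\cU_\pm(t)$ be the unitary solution of $\cD_\pm\cU_\pm=0$, $\cU_\pm(0)=1$. Complex conjugation exchanges $\cD_+$ and $\cD_-$. For $\phi$ at frequency $\lambda$, define
\begin{align*}
\|\phi\|_{W_\pm}&=\|\phi\|_{L^\infty L^2}+\lambda^{-\kappa}\|\cD_\pm\phi\|_{L^1L^2},\\
\|\phi\|_{St}&=\sup_{1\le\mu\le\lambda}\mu^{-1/2}\lambda^{-\alpha-\kappa}\Big(\sum_Q\|P_Q\phi\|_{L^2L^\infty}^2\Big)^{1/2},
\end{align*}
where $P_Q$ is a smooth partition of frequency space into cubes of side $\mu$.

\subsection{A Strichartz estimate with loss}

The next lemma combines the estimate with loss of Tataru \cite{Ta} with the refinement to cubes of Klainerman and Tataru \cite{KT}. We derive it from the following theorem of Tataru and of Koch and Tataru \cite{KoT}, stated in \cite[Theorem 1]{MMT}.

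\begin{thm}[Wave packets]\label{packets}
Let $q(t,x,\xi)$, $0\le t\le1$, be real, with $|\pa_{x,\xi}^\gamma q|\le C_\gamma$ for all $|\gamma|\ge2$. Let $S$ be the evolution operator of $D_t+q^w$ between two times, and $\Phi$ the corresponding Hamilton flow. Then $\Phi$ is bilipschitz. If $\psi_z$ is the normalized Gaussian packet of unit width centered at $z\in\R^6$, then $|\langle S\psi_z,\psi_{z'}\rangle|\lesssim_N\langle z'-\Phi(z)\rangle^{-N}$.
\end{thm}

\begin{lem}[Strichartz estimate]\label{str}
If $\phi$ is at frequency $\lambda$, then $\|\phi\|_{St}\lesssim\lambda^{-\epsilon}\|\phi\|_{W_\pm}$.
\end{lem}

\begin{proof}
Put $\rho=\frac{1+\kappa}{3-\kappa}>\kappa$ and $\sigma=\lambda^{(1+\rho)/2}=\lambda^{2/(3-\kappa)}$, so that $\lambda\sigma^{-\beta}=\lambda^\rho$. By (\ref{expo}) it suffices to bound the square sum by $\mu^{1/2}\sigma\log(2\lambda)\|\phi\|_{W_\pm}$. For $\mu\le\sigma$ this follows from Bernstein's inequality. We may therefore assume that $\lambda$ is large and $\sigma\le\mu\le c\lambda$, with $c$ small.

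Let $q=-\tau_\pm(S_\sigma u,\xi)\chi(\xi/\lambda)$, where $\chi$ is an annular cutoff equal to $1$ on a large neighborhood of the frequencies of $\phi$. By freezing,
\[
\|(\pa_t+iq^w)\phi\|\lesssim\|\cD_\pm\phi\|+\cB\lambda^\rho\|\phi\| .
\]
Divide $[0,T]$ into $O(\lambda^\rho)$ intervals $I$ such that $\int_I\cB\le c\lambda^{-\rho}$ and such that the integral of the right side over $I$ is $O(\|\phi\|_{W_\pm})$. Let $S(t,t')$ be the evolution of $\pa_t+iq^w$. We claim that, for $t,t'\in I$ and $\ell=|t-t'|$,
\begin{equation}\label{disp}
\|P_QS(t,t')P_{Q'}\|_{L^1\to L^\infty}\lesssim\min(\mu^3,\mu\lambda/\ell)\,\langle\operatorname{dist}(Q,Q')/\mu\rangle^{-4}.
\end{equation}
Given (\ref{disp}), the $TT^*$ argument and Duhamel's formula bound the square sum on $I$ by $(\mu\lambda\log\lambda)^{1/2}\|\phi\|_{W_\pm}$. Summing the squares over the intervals proves the lemma.

To prove (\ref{disp}), note that
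\[
|\pa_\xi^kq|\lesssim\lambda^{1-k},\qquad |\pa_x^j\pa_\xi^kq|\lesssim\cB\lambda^\rho\sigma^j\lambda^{-k}\quad(j\ge1).
\]
Let $\hbar=\max((\ell/\lambda)^{1/2},\mu^{-1})$, so that $\lambda^{-1}\le\hbar\le\sigma^{-1}$. In the variables $(x/\hbar,\hbar\xi)$, the derivatives of $q$ of order at least two are $O(\cB\lambda^\rho+\ell^{-1})$. This function has a bounded integral between $t'$ and $t$, so Theorem \ref{packets} applies after a change of the time variable. Expand $P_{Q'}\delta_y$ and $P_Q\delta_x$ in packets of width $\hbar$. The kernel in (\ref{disp}) is then bounded by
\begin{equation}\label{ker}
C_N\int\langle(x-x^t)/\hbar\rangle^{-N}\langle\hbar\operatorname{dist}(\eta,Q')\rangle^{-N}\langle\hbar\operatorname{dist}(\eta^t,Q)\rangle^{-N}\,d\eta,
\end{equation}
where $(x^t,\eta^t)$ is the trajectory issued from $(y,\eta)$ at time $t'$. We have $|\eta^t-\eta|\lesssim c\sigma\le c\mu$, which yields the last factor of (\ref{disp}).

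Since $\sigma^2\ell/\lambda\le c$, the linearized Hamilton equations give
\[
\pa_\eta x^t=\int_{t'}^tq_{\xi\xi}\,dt''+O(c\,\ell/\lambda).
\]
Where $\chi=1$, the matrix $q_{\xi\xi}$ is semidefinite with a fixed sign, its kernel is $\R\xi$, and its other eigenvalues have size $1/\lambda$. Hence, in a cube of side $\mu$ with center $\eta_0$, we have $|x^t(\eta)-x^t(\eta')|\gtrsim(\ell/\lambda)|\eta-\eta'|$ whenever $\eta-\eta'\perp\eta_0$. The integral of the first factor of (\ref{ker}) over such a cube is therefore
\[
\lesssim\mu\min\big(\mu^2,(\hbar\lambda/\ell)^2\big)\lesssim\min(\mu^3,\mu\lambda/\ell).
\]
The other factors make the sum over cubes converge. The region $\chi\ne1$ lies at distance $\gtrsim\lambda$ from $Q'$ and contributes $O(\hbar^{-3})$, which obeys the same bound.
\end{proof}

\subsection{Null forms}

Let $\nu\lesssim\lambda$. A symbol $m(u,\xi,\eta)$ is \emph{of type $(\nu,\lambda)$} if it is supported where $|\xi|\sim\nu$ and $|\eta|\sim|\xi+\eta|\sim\lambda$, and
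\[
|\pa_u^j\pa_\xi^k\pa_\eta^lm|\lesssim\nu^{-1/2-\alpha}\nu^{-k}\lambda^{-l}.
\]
Omitting powers of $2\pi$, we define an operator $m[f]$ and its transpose $m^t$ by
\[
m[f]\phi=\iint e^{ix\cdot(\xi+\eta)}m(u(t,x),\xi,\eta)\hat f(\xi)\hat\phi(\eta)\,d\xi\,d\eta,\qquad
\int f\,m^t(\phi,\psi)\,dx=\langle m[f]\phi,\psi\rangle .
\]
The kernel of $m$ is $O(\nu^{5/2-\alpha}\lambda^3\langle\nu y_1\rangle^{-N}\langle\lambda y_2\rangle^{-N})$. Hence $\|m[f]\|\lesssim\nu^{-1/2-\alpha}\|f\|_{L^\infty}$, and
\begin{equation}\label{bern}
|\langle m[f]\phi,\psi\rangle|\lesssim\nu^{1-\alpha}\|f\|\,\|\phi\|\,\|\psi\| .
\end{equation}
Let $f$ be at frequency $\nu$ and $\phi$ at frequency $\lambda$. Separating variables, and for $m^t$ splitting $\phi$ into cubes of side $\nu$, we get
\begin{equation}\label{crude}
\big\|\,\|m[f]\|\,\big\|_{L^2(0,T)}\lesssim\nu^\kappa\|f\|_{St},\qquad
\|m^t(\phi,\psi)\|_{L^2L^2}\lesssim\nu^\kappa(\lambda/\nu)^{\alpha+\kappa}\|\phi\|_{St}\|\psi\|_{L^\infty L^2}.
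\end{equation}
Our task is to remove the factor $\nu^\kappa$ when $m$ is null.

For a path $\Gamma$ in a Banach space, put
\[
|\Gamma|_{V^p}=\sup\Big(\sum_j\|\Gamma(t_{j+1})-\Gamma(t_j)\|^p\Big)^{1/p},
\]
the supremum being over partitions of $[0,T]$. Let $\|\Gamma\|_{V^p}=\sup\|\Gamma\|+|\Gamma|_{V^p}$ and $\Var\Gamma=|\Gamma|_{V^1}$. Since $p<2$, Young's inequality \cite{Y} gives, for continuous paths of operators $\Gamma$ and vectors $y$,
\begin{equation}\label{young}
\Big\|\int_0^t(d\Gamma)\,y\Big\|_{V^p}\lesssim|\Gamma|_{V^p}\|y\|_{V^p}.
\end{equation}

Fix real cutoffs $\chi^0,\chi^1$ to large annuli, with $\chi^1=1$ on the support of $\chi^0$. The \emph{momentum at frequency $\lambda$} is the family ${\bf P}_\lambda$ of the four operators $\chi^0(D/\lambda)$ and $\lambda^{-1}D_a\chi^1(D/\lambda)$. Put
\[
K=\sup_{\lambda,\pm}|\cU_\pm^*{\bf P}_\lambda\cU_\pm|_{V^p}.
\]
This is finite, because $u$ is smooth and so $[H_\pm,{\bf P}_\lambda]$ is uniformly bounded. We will show in Lemma \ref{mom} that $K\le1$.

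\begin{prop}[Null form estimates]\label{nf}
Let $m$ be of type $(\nu,\lambda)$ and null for the signs $\iota_1,\iota_2,\iota_3$. Let $f$ be at frequency $\nu$, and $\phi,\psi$ at frequency $\lambda$. Then
\begin{align}
\Big|\int_0^t\cU_{\iota_3}^*m[f]\,\cU_{\iota_2}\Big|_{V^p}&\lesssim\nu^{-\epsilon}(1+K)\|f\|_{W_{\iota_1}},\label{nfa}\\
\Big|\int_0^t\cU_{-\iota_1}^*m^t(\phi,\psi)\Big|_{V^p}&\lesssim\nu^{-\epsilon}(\lambda/\nu)^{\alpha+\kappa}\|\phi\|_{W_{\iota_2}}\|\psi\|_{W_{\iota_3}}.\label{nfb}
\end{align}
\end{prop}

\begin{proof}
By (\ref{crude}) we may assume that $\nu$ is large. Let $\Gamma$ be either path, divided by the factor that multiplies $\nu^{-\epsilon}$ on the right. By (\ref{crude}) and Lemma \ref{str}, $\Var\Gamma\lesssim\nu^\kappa$. It suffices to find a decomposition
\begin{equation}\label{split}
\Gamma=\Gamma'+\Gamma'',\qquad \Var\Gamma'\lesssim\nu^{-\epsilon},\qquad \sup\|\Gamma''\|\lesssim\nu^{-\alpha}.
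\end{equation}
Indeed, then $|\Gamma''|_{V^p}^p\lesssim\nu^{-(p-1)\alpha}\Var\Gamma''\lesssim\nu^{\kappa-(p-1)\alpha}$, and the exponent is negative by (\ref{expo}).

\smallskip\noindent{\bf Step 1: Angular decomposition.}
Put $\Omega_*=\nu$ if $\iota_2=\iota_3$, and $\Omega_*=\lambda$ otherwise. Let $\theta$ be the distance from $\{\Omega=0\}$ in the variables $(\xi/\nu,\eta/\lambda)$, capped at $1$. The identity
\[
|\xi|_u+|\eta|_u-|\xi+\eta|_u=\frac{2(|\xi|_u|\eta|_u-\langle\xi,\eta\rangle_u)}{|\xi|_u+|\eta|_u+|\xi+\eta|_u}
\]
and its permutations show that $|\Omega|\sim\Omega_*\theta^2$. A dyadic partition in $\theta$ gives
\[
m=m_0+\sum_{\nu^{-1/3}\le\theta\le1}\Omega\,q_\theta ,
\]
where $m_0$ is supported in $\theta\lesssim\nu^{-1/3}$. As $m$ is null, $m_0$ and its $u$-derivatives are $O(\nu^{-\alpha})$ in $L^\infty_\eta L^2_\xi$. The Cauchy--Schwarz inequality in $\xi$ therefore gives
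\begin{equation}\label{m0}
\|m_0[f]\|\lesssim\nu^{-\alpha}\|f\| .
\end{equation}

Split $q_\theta$ according to caps $\omega$ of size $\theta$ on the sphere. Each piece is supported in a product of two plates directed along $\pm\omega$, with dimensions $\nu\times\theta\nu\times\theta\nu$ and $\lambda\times\theta\lambda\times\theta\lambda$. After rescaling the plates to unit size, $\nu^{1/2+\alpha}m/\theta^2$ and $\Omega/(\Omega_*\theta^2)$ are smooth functions with uniform bounds, and the second is bounded away from zero on the support of the piece. By Fourier series, $q_\theta$ is thus a rapidly convergent sum of symbols
\[
q=c_*F(u)\sum_\omega a_\omega(\xi)b_\omega(\eta),\qquad c_*=\nu^{-1/2-\alpha}\Omega_*^{-1},
\]
with bump functions $a_\omega,b_\omega$ adapted to the plates. After a finite subdivision we may assume that $|\xi+\eta|\sim\lambda$ near their supports. We treat one such $q$. The sum over $\theta$ costs at most a factor $\log\nu$.

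\smallskip\noindent{\bf Step 2: A product rule.}
Put $f_\omega=c_*(S_{c\theta\nu}F(u))\,a_\omega(D)f$, with $c$ small. By Bernstein's inequality and orthogonality,
\begin{equation}\label{fom}
\|f_\omega\|_{\ell^2L^\infty}\lesssim\theta\nu^{-\alpha}(\nu/\Omega_*)\|f\| .
\end{equation}
Here and below $\ell^2$ refers to $\omega$. We also have
\begin{align}
\|a_\omega(D)H_\pm f-\tau_\pm(u,D)a_\omega(D)f\|_{\ell^2L^\infty}&\lesssim\cB\nu(\theta\nu)^{-\beta}\,\theta\nu^{3/2}\|f\|,\label{c1}\\
\|[H_\pm,b_\omega(D)]\phi\|_{\ell^2L^2}&\lesssim\cB\lambda(\theta\lambda)^{-\beta}\|\phi\| .\label{c2}
\end{align}
To see (\ref{c1}), split each coefficient at frequency $\theta\nu$. The high part is $O(\cB(\theta\nu)^{-\beta})$, so its contributions are estimated one at a time, by orthogonality and Bernstein's inequality. The low part only sees the portion of $f$ in an enlarged plate, and there we freeze. The proof of (\ref{c2}) is the same.

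For an operator $B$, write $\cD B=\pa_tB-iH_{\iota_3}B+iBH_{\iota_2}$. This is the derivative of $B$ along the two flows: $\pa_t(\cU_{\iota_3}^*B\cU_{\iota_2})=\cU_{\iota_3}^*(\cD B)\cU_{\iota_2}$. Regard $f_\omega$ as a multiplication operator. On functions with frequencies near the support of $b_\omega$ (or anywhere in $|\eta|\sim\lambda$, if $\nu\ll\lambda$), we claim that
\begin{equation}\label{leib}
\cD f_\omega=i\,(c_*\Omega Fa_\omega)[f]+R_\omega,\qquad
\Big(\sum_\omega\|R_\omega\|^2\Big)^{1/2}\lesssim J(t):=\nu^{-\alpha}\big(\cB\nu^\kappa\|f\|+\|\cD_{\iota_1}f\|\big).
\end{equation}
Indeed, by (\ref{coef}) and (\ref{c1}),
\begin{equation}\label{dtf}
\pa_tf_\omega=ic_*F(u)\tau_{\iota_1}(u,D)a_\omega(D)f+O_{\ell^2L^\infty}(J).
\end{equation}
The operator $H_{\iota_3}f_\omega-f_\omega H_{\iota_2}$ has a kernel of width $1/\lambda$ and of $L^1$ size $\Omega_*\|f_\omega\|_{L^\infty}$. When $\iota_2=\iota_3$, this is because the kernel contains the difference $f_\omega(x)-f_\omega(y)$. Freezing turns it into the operator with symbol $c_*F a_\omega(\tau_{\iota_3}(\xi+\eta)-\tau_{\iota_2}(\eta))$. The $\ell^2$ norm of the error is
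\[
\lesssim\cB(\theta\nu)^{-\beta}c_*\Omega_*\,\theta\nu^{3/2}\|f\|\lesssim J .
\]
This proves (\ref{leib}). These estimates hold for any $f\in L^2$, since only its frequencies $\sim\nu$ enter.

\smallskip\noindent{\bf Step 3: The cases that do not involve $K$.}
Let $B[f]$ be the sum of the operators $\sum_\omega f_\omega b_\omega(D)$ over all $q$ and $\theta$. We use (\ref{m0})--(\ref{leib}) and the Cauchy--Schwarz inequality in $\omega$. This gives $\|B[f]\|\lesssim\nu^{-\alpha}\|f\|$ and
\begin{equation}\label{hom}
\|\cD B[f]-i\,m[f]\|\lesssim\log\nu\,\Big(J+\cB\nu^{-\alpha}\lambda^\kappa\frac\nu{\Omega_*}\|f\|\Big).
\end{equation}
If $\nu\sim\lambda$ or $\iota_2\ne\iota_3$, then $\lambda^\kappa\nu/\Omega_*\lesssim\nu^\kappa$. The right side of (\ref{hom}) then has integral $O(\nu^{\kappa-\alpha}\log\nu\,\|f\|_{W_{\iota_1}})$. So (\ref{split}) holds for the path in (\ref{nfa}), with $\Gamma''$ proportional to $\cU_{\iota_3}^*B[f]\cU_{\iota_2}$.

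For (\ref{nfb}), take $f=\cU_{\iota_1}f_0$ with $\|f_0\|=1$, so that $\cD_{\iota_1}f=0$. By (\ref{hom}),
\[
\Big|\frac d{dt}\langle B[f]\phi,\psi\rangle-i\langle m[f]\phi,\psi\rangle\Big|
\lesssim\nu^{-\alpha}\log\nu\,\big(\cB\lambda^\kappa\|\phi\|\|\psi\|+\|\cD_{\iota_2}\phi\|\|\psi\|+\|\phi\|\|\cD_{\iota_3}\psi\|\big).
\]
The expression inside the absolute value is linear in $f_0$, so duality gives (\ref{split}). This proves (\ref{nfb}) in all cases.

\smallskip\noindent{\bf Step 4: The case $\nu\ll\lambda$, $\iota_2=\iota_3$ of (\ref{nfa}).}
The term $\lambda^\kappa$ in (\ref{hom}) comes from (\ref{c2}) and is now too large. We avoid it by transporting the multipliers with the flow $\cU=\cU_{\iota_2}$.

Put $\varrho=(1+K)\nu^{-\alpha}$. By the definition of $K$, we can divide $[0,T]$ into $O(\nu^{p\alpha})$ intervals $[t_j,t_{j+1}]$ on each of which $\cU^*{\bf P}_\lambda\cU$ stays within $\varrho$ of its value at $t_j$. On such an interval, put
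\[
b^\sharp=Wb(D)W^*,\qquad W=\cU(t)\cU(t_j)^* .
\]
The map $b\mapsto b^\sharp$ is multiplicative and $\cD b^\sharp=0$. Also $\|b^\sharp_\omega\phi\|_{\ell^2L^2}\lesssim\|\phi\|$.

Let $b$ be supported where $\chi^0(\cdot/\lambda)=1$, and let $k$ be its kernel. Then
\[
b(D)=\chi^0(D/\lambda)\int k(y)e^{-iy\cdot D\chi^1(D/\lambda)}\,dy .
\]
Since $\|e^{iX}-e^{iY}\|\le\|X-Y\|$ for self-adjoint $X,Y$, we obtain
\begin{equation}\label{lip}
\|b^\sharp-b(D)\|\lesssim\varrho\int|k(y)|\langle\lambda y\rangle\,dy .
\end{equation}
This is $O(\varrho)$ for bumps at scale $\lambda$, and $O(\varrho/\theta)$ for bumps adapted to plates.

Define $m^\sharp[f]$ like $m[f]$, with each multiplier $b(D)$ in the variable $\eta$ replaced by $b^\sharp$. The bound (\ref{m0}) holds for $m_0^\sharp$ with the same proof. By (\ref{lip}),
\begin{equation}\label{msharp}
\|m^\sharp[f]-m[f]\|\lesssim\varrho\,\nu^{-1/2-\alpha}\|f\|_{L^\infty}.
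\end{equation}
Put $z(t)=\nu^{-1/2-\alpha}\|a_\omega(D)f\|_{\ell^2L^\infty}$. A plate is covered by $O(1/\theta)$ cubes of side $\theta\nu$. Therefore
\[
\int_0^Tz\,dt\lesssim\nu^\kappa\|f\|_{St}.
\]
The same bound holds for the integral of $\nu^{-1/2-\alpha}\|f\|_{L^\infty}$.

Let $B^\sharp=\sum_\omega f_\omega b_\omega^\sharp$, so that $\|B^\sharp\|\lesssim\theta\nu^{-\alpha}\|f\|$ by (\ref{fom}). Let $\chi$ be a bump at scale $\lambda$ equal to $1$ on the supports of all $b_\omega$. Inside each interval,
\[
\cD B^\sharp=\sum_\omega(\cD f_\omega)\chi(D)b_\omega^\sharp+\sum_\omega(\cD f_\omega)(\chi^\sharp-\chi(D))b_\omega^\sharp .
\]
On all of $L^2$ we have $\|[H_\pm,f_\omega]\|\lesssim\nu\|f_\omega\|_{L^\infty}$. Indeed, the dyadic pieces of $H_\pm$ at frequencies $\lesssim\nu$ have total norm $O(\nu)$. The other pieces give almost orthogonal commutators of norm $O(\|\nabla f_\omega\|_{L^\infty})$. With (\ref{dtf}) and (\ref{lip}), this bounds the second sum by $C(\varrho z+J)$.

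In the first sum we use (\ref{leib}). Expand $\Omega\chi/\nu$ in products of functions of $u$, bumps in $\xi$ at scale $\nu$, and bumps $b$ in $\eta$ at scale $\lambda$. Replacing each $b(D)$ by $b^\sharp$ costs $O(\varrho z)$. As $b^\sharp b_\omega^\sharp=(bb_\omega)^\sharp$, we conclude that
\begin{equation}\label{homs}
\|\cD B^\sharp-i(\Omega q)^\sharp[f]\|\lesssim\varrho z+J .
\end{equation}

At the end of an interval, $B^\sharp$ jumps by $\sum_\omega f_\omega(b_\omega(D)-b_\omega^\sharp)$. Choose enlarged bumps $\tilde b_\omega$ with $\tilde b_\omega b_\omega=b_\omega$, and write
\[
b_\omega^\sharp-b_\omega(D)=(\tilde b_\omega^\sharp-\tilde b_\omega(D))\,b_\omega^\sharp+\tilde b_\omega(D)(b_\omega^\sharp-b_\omega(D)).
\]
For the first term we use the Cauchy--Schwarz inequality in $\omega$. For the second we use that the ranges of the operators $f_\omega\tilde b_\omega(D)$ lie in frequency cones of bounded overlap. By (\ref{fom}) and (\ref{lip}), the jump has norm
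\[
\lesssim(\varrho/\theta)\|f_\omega\|_{\ell^2L^\infty}\lesssim\varrho\,\nu^{-\alpha}\|f\| .
\]

Now sum over $q$ and $\theta$, and let $\Gamma''$ be the normalized sum of the paths $-i\cU^*B^\sharp\cU$. The variation of $\Gamma'=\Gamma-\Gamma''$ comes from (\ref{m0}), (\ref{msharp}), (\ref{homs}) and the jumps. It is
\[
\lesssim\log\nu\,\big(\nu^{\kappa-\alpha}+\nu^{(p-2)\alpha}\big)\lesssim\nu^{-\epsilon}.
\]
This proves (\ref{split}).
\end{proof}

\section{Energy estimates}\label{s5}

Let $L=\pa_t^2-\cN'(u)$ be the linearized operator. For $v\in C^\infty([0,T],H^\infty)$ and $r\ge0$, put
\begin{gather*}
\bv_\lambda=\lambda^{\alpha-\frac12}P_\lambda(\lambda v,\pa_tv),\qquad {\bf F}_\lambda=\lambda^{\alpha-\frac12}P_\lambda(0,Lv),\\
\|v\|_r^2=\sum_\lambda\lambda^{2r}\big(\|\bv_\lambda\|_{L^\infty L^2}+\|\bv_\lambda\|_{St}+\|{\bf F}_\lambda\|_{L^1L^2}\big)^2 .
\end{gather*}
We write $v[t]=(v(t),\pa_tv(t))$ and $\mathcal H^r=H^{\frac12+\alpha+r}\times H^{-\frac12+\alpha+r}$.

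We assume that $u=\bar u+\varphi$ is smooth with values in $\cK$. The function $\bar u$ has frequencies $|\xi|\le1$ and bounded derivatives, and $\varphi\in C^\infty([0,T],H^\infty)$. We put $N_r=\|\varphi\|_r+\sum_a\|\pa_a\varphi\|_r$ and assume that
\begin{equation}\label{M}
\|\bar u\|_{L^\infty}+\|\pa_t\bar u\|_{L^\infty}+N_0\le M .
\end{equation}
This implies (\ref{bg}). Implicit constants and $C$ may depend on $M$, $\cK$ and $r$. The constant $C_0$ does not depend on $M$.

\begin{prop}[Energy estimates]\label{energy}
Let $r\ge0$ and $d\in\R$. If $T$ is small in terms of $M,\cK,r,d$, then for $\jx^dv\in C^\infty([0,T],H^\infty)$,
\[
\|\jx^dv\|_r\le C_0\big(\|\jx^dv[0]\|_{\mathcal H^r}+\|\jx^dLv\|_{L^1H^{\alpha-1/2+r}}\big)+CT^\epsilon N_r\|\jx^dv\|_0 .
\]
For $r=0$ the last term can be omitted.
\end{prop}

The commutator $[L,\jx^d]\jx^{-d}$ has order one. By the Sobolev product estimates, it maps $v$ into $L^1H^{\alpha-1/2+r}$ with norm $O(T(\|v\|_r+N_r\|v\|_0))$. It therefore suffices to treat $d=0$.

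Below, $e_\lambda$ denotes any sequence with
\[
\Big(\sum_\lambda\lambda^{2r}e_\lambda^2\Big)^{1/2}\lesssim\|v\|_r+N_r\|v\|_0 .
\]
Fix a large absolute constant $\lambda_0$. For $\lambda\ge\lambda_0$, cut off the symbols in (\ref{proj}) to a large annulus $|\xi|\sim\lambda$, and put
\[
w_\lambda^\pm=T_{\Pi_\pm}\bv_\lambda,\qquad w_\lambda^0=T_{\Pi_0}\bv_\lambda,\qquad \bv_\lambda=w_\lambda^++w_\lambda^-+w^0_\lambda .
\]
Put also $\bu_\lambda=\lambda^{\alpha+1/2}P_\lambda(\lambda u,\pa_tu)$. This is the sum over $a$ of the multipliers $\lambda\pa_a\Delta^{-1}$ applied to the functions $\bv_\lambda$ of $v=\pa_a\varphi$. Whatever we prove for $\bv_\lambda$ thus also gives a decomposition and bounds for $\bu_\lambda$.

\subsection{The equations for the modes}

\begin{lem}[Paralinearization]\label{para}
For $\lambda\ge\lambda_0$, each of the expressions
\[
Z_\lambda=\pa_t\bv_\lambda-T_A\bv_\lambda-{\bf F}_\lambda,\qquad Z_\lambda^\pm=\cD_\pm w_\lambda^\pm-T_{\Pi_\pm}{\bf F}_\lambda
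\]
is the sum of a remainder of norm $O(e_\lambda)$ in $L^2L^2$ and of terms
\begin{equation}\label{terms}
m[\bu_\nu]\bv_{\lambda'},\qquad m[\bv_\nu]\bu_{\lambda'},\qquad (\lambda/\mu)^{2\alpha}m^t(\bv_\mu,\overline{\bu_{\mu'}}).
\end{equation}
In the first two, $\lambda_0\le\nu\lesssim\lambda'\sim\lambda$ and $m$ is of type $(\nu,\lambda')$. In the third, $\mu\sim\mu'\gg\lambda$ and $m$ is of type $(\lambda,\mu)$.

In the case of $Z_\lambda^\pm$, the symbols become null when they are composed with $\Pi_+$ or $\Pi_-$ in each of their two arguments. The signs are those of the three waves involved.
\end{lem}

\begin{proof}
Write $\cN'(u)v=c_2\bd^2v+c_1\pa v+c_0v$, where
\[
c_2={\bf a}(u),\qquad c_1=2{\bf b}(u)\pa u,\qquad c_0={\bf a}'(u)\bd^2u+{\bf b}'(u)(\pa u,\pa u).
\]

{\it The principal terms.} Consider first the part of $Z_\lambda$ or $Z_\lambda^\pm$ that remains when $\cN'(u)v$ is replaced by $(S_\lambda c_2)\bd^2v$ and $\pa_tT_{\Pi_\pm}$ is left out. It is a rapidly convergent sum of expressions
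\[
\lambda\int k(y)\prod_jF_j(u(x-y_j))\,\bv_{\lambda'}(x-y_0)\,dy,
\]
with integrable kernels $k$ of width $1/\lambda$. Expand each $F_j$ about the value $u(x)$.

The terms of order zero add up to an operator whose symbol vanishes identically in $u$, by (\ref{proj}). The terms of second order are $O(\cB\lambda^{1-\alpha-\beta}\|\bv_{\lambda'}\|)$, because $|u(x-y)-u(x)|^2\lesssim\cB|y|^{\alpha+\beta}$. They are remainders, since $1-\alpha-\beta=\kappa-\alpha<0$.

The terms of first order form a bilinear operator in $(u,\bv_{\lambda'})$. Its symbol has size $\lambda$ and is smooth at scale $\lambda$. At zero frequency of $u$ it is the $u$-derivative of the symbol of order zero, so it vanishes there. It thus has size $\nu$ on $P_\nu u$, which gives terms of the first kind in (\ref{terms}). By (\ref{coef}), $\pa_tT_{\Pi_\pm}$ also gives such terms and a remainder.

{\it The other terms.} In $P_\lambda\big(((1-S_\lambda)c_2)\bd^2v+c_1\pa v+c_0v\big)$, decompose both factors dyadically. Bony's paralinearization and the paraproduct estimates \cite[Chapter 2]{BCD} give, for $\mu\ge\lambda_0$,
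\[
P_\mu c_2={\bf a}'(u)P_\mu u+r_{2,\mu},\quad P_\mu c_1=2{\bf b}(u)\pa P_\mu u+r_{1,\mu},\quad P_\mu c_0={\bf a}'(u)\bd^2P_\mu u+r_{0,\mu}.
\]
Apart from terms due to $\bar u$, which are $O(\mu^{-N})$ in $L^\infty$ for all $N$, the errors satisfy
\[
\sum_\mu\mu^{2(\alpha-\frac12+k+r+\beta)}\|r_{k,\mu}\|^2\lesssim\cB^2N_r^2 .
\]
The cubic term $b'(u)(\pa u,\pa u)$ is included in $r_{0,\mu}$, since $\pa\varphi\,\pa\varphi$ has norm $O(\cB N_r)$ in $H^{1/2+\alpha+r-\kappa}$.

After freezing, the leading parts give the terms (\ref{terms}). For the sizes, let $u$, $v$ and the output have the frequencies $\lambda_1,\lambda_2,\lambda$. A term with $k$ derivatives on $v$ has a symbol of size
\[
\lambda_1^{\frac12-\alpha-k}\lambda_2^{k-\frac12-\alpha}\lambda^{\alpha-\frac12},
\]
and $k=2$ occurs only for $\lambda_1\gtrsim\lambda$. This agrees with (\ref{terms}) in each case.

Let $\nu$ be the lowest of the three frequencies. The errors $r_{k,\mu}$ and the errors of freezing gain a factor $\cB\nu^{-\beta}$ over (\ref{bern}). This leaves the summable factor $\cB\nu^{\kappa-\alpha}$, so they are remainders. Terms with a factor of frequency below $\lambda_0$ are also remainders, since that factor is bounded.

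{\it The null property.} By construction, the symbols at a point $u\in\cK$ are localized pieces of the bilinear part of the expansion of $Z_\lambda^\pm$ about the constant background $u$. Evaluate this bilinear part on the plane waves $v_1,v_2$ of Lemma \ref{null}, with $v_1$ perturbing $u$ and $v=v_2$. There are three contributions.
\begin{itemize}
\item The variation of $T_{\Pi_\pm}$ gives a plane wave on which the unperturbed $\cD_\pm$ acts as multiplication by $i\Omega$.
\item The variation of $H_\pm$ gives multiples of $\pa_u\tau_\pm(u,\eta)h_1$ and $\pa_u\tau_\pm(u,\xi+\eta)h_1$.
\item The term $T_{\Pi_\pm}{\bf F}_\lambda$ gives a multiple of $\Pi_\pm(0,\cN''(u)(v_1,v_2))$.
\end{itemize}
All three are null by Lemma \ref{null}. In the third term of (\ref{terms}), two of the waves are conjugated, which only relabels the frequencies and signs in $\Omega$.
\end{proof}

Put $I_\lambda=\|\bv_\lambda(0)\|+\|{\bf F}_\lambda\|_{L^1L^2}$.

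\begin{lem}[First bounds]\label{first}
For $\lambda\ge\lambda_0$ we have $\|w_\lambda^\pm\|_{W_\pm}\lesssim e_\lambda$ and
\begin{equation}\label{w0}
\|w_\lambda^0\|_{L^1L^2}\lesssim\lambda^{-\beta}e_\lambda,\qquad
\|w^0_\lambda\|_{L^\infty L^2}\le C_0I_\lambda+(T^\epsilon+\lambda^{-\alpha})e_\lambda .
\end{equation}
For all $\lambda$ we have $\|\bv_\lambda\|_{St}\le T^\epsilon e_\lambda$. For $\lambda\le T^{-1/2}$ we have $\|\bv_\lambda\|_{L^\infty L^2}\le I_\lambda+T^\epsilon e_\lambda$.
\end{lem}

\begin{proof}
Apply (\ref{crude}) to the terms (\ref{terms}). The sum over $\mu$ converges because $2\alpha>\alpha+\kappa$. We get
\begin{equation}\label{Z}
\|Z_\lambda\|_{L^2L^2}+\|Z_\lambda^\pm\|_{L^2L^2}\lesssim\lambda^\kappa e_\lambda .
\end{equation}
This gives the bound in $W_\pm$. Integrating $\pa_t\bv_\lambda$ in time gives the last assertion; for $\lambda<\lambda_0$ we use the product estimates in place of (\ref{Z}).

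The spectrum of $\tilde A=A\Pi_0-\lambda(1-\Pi_0)$ lies in $\operatorname{Re}z\le-c\lambda$. Let $\Sigma$ be the positive square root of $\lambda\int_0^\infty e^{t\tilde A^*}e^{t\tilde A}dt$, and put $A'=\Sigma\tilde A\Sigma^{-1}$. Then
\[
A'+A'^*=-\lambda\Sigma^{-2},\qquad \Sigma\Pi_0A=A'\Sigma\Pi_0 .
\]
For $y=T_{\Sigma\Pi_0}\bv_\lambda$, freezing and (\ref{coef}) give
\[
\frac d{dt}\|y\|+c\lambda\|y\|\le C_0\|{\bf F}_\lambda\|+C\|Z_\lambda\|+C\cB\lambda^\kappa\|\bv_\lambda\| .
\]
The last two terms are $O(\lambda^\kappa e_\lambda)$ in $L^2(0,T)$. Hence $\|y\|_{L^1L^2}\lesssim\lambda^{\kappa-1}e_\lambda$ and
\[
\|y\|_{L^\infty L^2}\le C_0I_\lambda+\min(T,\lambda^{-1})^{1/2}\lambda^\kappa e_\lambda\le C_0I_\lambda+T^{1/2-\kappa}e_\lambda .
\]
Moreover $\|w_\lambda^0-T_{\Sigma^{-1}}y\|\lesssim\min(\lambda^{-\alpha},\cB\lambda^{-\beta})\|\bv_\lambda\|$. This proves (\ref{w0}).

By (\ref{w0}), $\|w_\lambda^0\|_{L^2L^2}\lesssim\lambda^{-\beta/2}e_\lambda$. Since $\alpha+\kappa>(1+\kappa)/2$, Bernstein's inequality gives $\|w^0_\lambda\|_{St}\lesssim\lambda^{-\epsilon}e_\lambda$. Lemma \ref{str} gives the same bound for $w_\lambda^\pm$. Finally $\|\bv_\lambda\|_{St}\lesssim T^{1/2}\lambda e_\lambda$ by Bernstein's inequality, and we take a geometric mean of the two bounds.
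\end{proof}

\subsection{The momentum and the propagating modes}

\begin{lem}[Variation of the momentum]\label{mom}
If $T$ is small, then $K\le1$.
\end{lem}

\begin{proof}
We have $\pa_t(\cU_\pm^*{\bf P}_\lambda\cU_\pm)=i\,\cU_\pm^*[{\bf P}_\lambda,H_\pm]\cU_\pm$. For bounded $\lambda$ the variation is $O(T)$. For large $\lambda$, expand the commutator like the principal terms in Lemma \ref{para}. We obtain
\[
[{\bf P}_\lambda,H_\pm]=\sum_{\lambda_0\le\nu\lesssim\lambda}m[\bu_\nu]+O(\cB),
\]
where each $m$ is a finite sum of symbols of types $(\nu,\lambda')$ with $\lambda'\sim\lambda$. These come from the variation of $H_\pm$. By Lemma \ref{null}, $m\Pi_+$ and $m\Pi_-$ are null, with $\iota_2=\iota_3=\pm$.

We bound the contribution of $m[\bu_\nu]$ to $K$ in two ways. By (\ref{crude}) it is $O(T^{1/2}\nu^\kappa)$.

For the second bound, split $\bu_\nu$ into its three modes. By (\ref{bern}) and (\ref{w0}), the damped mode contributes $O(\nu^{1-\alpha-\beta})$. For the other two modes, freezing shows that $w_\nu^\pm=T_{\Pi_\pm}w_\nu^\pm$ up to a relative error $\cB\nu^{-\beta}$. So we may replace $m$ by $m\Pi_\pm$, again at the cost $O(\nu^{1-\alpha-\beta})$. Now (\ref{nfa}) gives the bound $C\nu^{-\epsilon}(1+K)$.

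A geometric mean of the two bounds is $CT^\epsilon\nu^{-\epsilon}(1+K)$. Summing over $\nu$ gives $K\le CT^\epsilon(1+K)$. As $K$ is finite, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
For $\lambda\ge\lambda_0$, put $X_\lambda(v)=\sum_\pm\|\cU_\pm^*w_\lambda^\pm\|_{V^p}$. Since $v$ is smooth, these numbers decrease rapidly. We have
\[
\cU_\pm^*w_\lambda^\pm(t)=w_\lambda^\pm(0)+\int_0^t\cU_\pm^*\big(T_{\Pi_\pm}{\bf F}_\lambda+Z_\lambda^\pm\big)\,dt' .
\]
The remainder in Lemma \ref{para} contributes $O(T^{1/2}e_\lambda)$ to the $V^p$ norm.

In each term (\ref{terms}), split both arguments into their three modes, and let $\nu$ be the lowest frequency. If one of the modes is damped, (\ref{bern}) and (\ref{w0}) give a bound in $L^1L^2$ with the factor $\nu^{\kappa-\alpha}$. Otherwise we insert the projections $\Pi_\pm$ into the symbol, at the same cost, and the symbol becomes null.

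For the first two kinds of terms we then apply (\ref{nfa}) and (\ref{young}). The low frequency wave is measured in $W_\pm$, by Lemma \ref{first} with $r=0$, and the high frequency wave in $V^p$. For the third kind we apply (\ref{nfb}), which leaves the summable factor $(\lambda/\mu)^{\alpha-\kappa}$.

Each of these bounds gains $\nu^{-\epsilon}$. The bound (\ref{crude}) for the same term has the factor $T^{1/2}\nu^\kappa$ instead. Taking geometric means and summing, we obtain
\begin{equation}\label{X}
X_\lambda(v)\le C_0I_\lambda+T^\epsilon e_\lambda+CT^\epsilon\sum_{\lambda'\sim\lambda}\Big(X_{\lambda'}(v)+\|v\|_0\sum_aX_{\lambda'}(\pa_a\varphi)\Big).
\end{equation}

Take first $v=\pa_a\varphi$. For small $T$ the last sum is absorbed, and we find $\|\lambda^rX_\lambda(\pa_a\varphi)\|_{\ell^2}\lesssim N_r$. For general $v$, (\ref{X}) now gives
\[
\|\lambda^rX_\lambda(v)\|_{\ell^2}\le C_0\|\lambda^rI_\lambda\|_{\ell^2}+CT^\epsilon(\|v\|_r+N_r\|v\|_0).
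\]
Since $\cU_\pm$ is unitary, $X_\lambda(v)$ controls $\|w^\pm_\lambda\|_{L^\infty L^2}$. Lemma \ref{first} controls the damped mode for $\lambda>T^{-1/2}$, the frequencies $\lambda\le T^{-1/2}$, and the $St$ norms. Hence $\|v\|_r$ obeys the same bound, and we absorb the term $CT^\epsilon\|v\|_r$.
\end{proof}

\begin{rem}[Damped systems]\label{damped}
Consider an operator
\[
\tilde Lv=\pa_t^2v-\tilde{\bf a}(u)\bd^2v-\tilde{\bf b}(u)(\pa u,\hat\pa v)
\]
whose characteristic roots all satisfy $\operatorname{Re}z\le-c|\xi|$. Proposition \ref{energy} holds with $\tilde L$ acting on $v$, under the same assumption (\ref{M}) on $u$. Indeed $\Pi_0=1$ in this case, so the expansion of $Z_\lambda$ and Lemma \ref{first} suffice.
\end{rem}

\section{Local existence for the reduced system}\label{s6}

\begin{thm}[Well-posedness of the reduced system]\label{lwp}
Let $s>2-\frac{\sqrt5}2$ and $\delta>-\frac32$. Let $\cK_0\subset\mathcal O$ be compact and $R>0$. Consider the data $(u_0,u_1)$ with $u_0(\R^3)\subset\cK_0$ and $\|(u_0-\m,u_1)\|_\cY\le R$. There are $T,C>0$ and a neighborhood in $\cY$ of this set with the following properties.

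For smooth data in the neighborhood, (\ref{N}) has a unique smooth solution on $[0,T]$. The solution map $(u_0-\m,u_1)\mapsto(u-\m,\pa_tu)$ extends to a continuous map from the neighborhood to $C([0,T],\cY)$. The extended map gives solutions of (\ref{N}) with values in a fixed compact subset of $\mathcal O$, and
\[
\sup_t\|(u-\m,\pa_tu)\|_\cY\le C\|(u_0-\m,u_1)\|_\cY .
\]
\end{thm}

\begin{proof}
Let $\cK\subset\mathcal O$ be a compact neighborhood of $\cK_0$. Cut off ${\bf a}$ and ${\bf b}$ outside a neighborhood of $\cK$, so that they are defined everywhere. Put $d=\delta+s+1>0$ and $r_s=s-\frac12-\alpha\ge0$, and write
\[
|\varphi[t]|_r=\|\jx^d\varphi[t]\|_{\mathcal H^{r+1}} .
\]
By Lemma \ref{wt}(a), $|\cdot|_{r_s}$ dominates the norm of $\cY$.

\smallskip\noindent{\bf The low frequencies.}
Let $\bar u$ solve
\[
\pa_t^2\bar u=P\cN(\bar u),\qquad \bar u[0]=(\m+P(u_0-\m),Pu_1).
\]
Consider the pairs $(\bar u-\m,\pa_t\bar u)\in\cY$ with frequencies $|\xi|\le1$. By Lemma \ref{wt}(b), $\pa_t\bar u$ and all spatial derivatives of $\bar u$ and $\pa_t\bar u$ belong to $H_{s+1,\delta}\cap H_{s,\delta+1}$. By the algebra properties, $\cN(\bar u)$ and all its spatial derivatives belong to $H_{s,\delta+1}$, and they depend smoothly on the pair.

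So $\bar u$ solves an ordinary differential equation in a Banach space. It exists for a time depending on $R$ and depends smoothly on its data. By Lemma \ref{wt}(a), $\jx^d(1-P)\cN(\bar u)\in H^\infty$.

Write $u=\bar u+\varphi$. Then $|\varphi[0]|_{r_s}\lesssim R$ by Lemma \ref{wt}(a), and
\begin{equation}\label{phi}
\pa_t^2\varphi=\cN(\bar u+\varphi)-\cN(\bar u)+(1-P)\cN(\bar u).
\end{equation}
From now on we regard $\bar u[0]$ and $\varphi[0]$ as independent data. We write $\|\bar u\|$ for the norm of $(\bar u-\m,\pa_t\bar u)$ in $C([0,T],\cY)$.

\smallskip\noindent{\bf Smooth solutions.}
With $\Sigma$ as in Lemma \ref{first}, the positive symbol
\[
\mathcal S=\Pi_+^*\Pi_++\Pi_-^*\Pi_-+\Pi_0^*\Sigma^2\Pi_0
\]
satisfies $\mathcal SA+A^*\mathcal S\le0$. The classical energy method for symmetrizable systems \cite[Chapter 5]{Tay} therefore applies to (\ref{phi}), the nonpositive term being discarded by the sharp G\aa rding inequality. For $\jx^d\varphi[0]\in H^\infty$ it gives a unique smooth solution, with $\jx^d\varphi\in H^\infty$, which depends differentiably on parameters. The solution continues as long as $u\in\cK$ and $|\varphi[t]|_{r_*}$ stays bounded, where $r_*$ is a fixed large number.

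\smallskip\noindent{\bf Uniform bounds.}
Let $\pa_\vartheta$ be one of the $\pa_a$, or the derivative with respect to a parameter in the data. From (\ref{phi}),
\begin{align*}
L\varphi&=\cN(u)-\cN(\bar u)-\cN'(u)\varphi+(1-P)\cN(\bar u),\\
L\pa_\vartheta\varphi&=(\cN'(u)-\cN'(\bar u))\pa_\vartheta\bar u+(1-P)\cN'(\bar u)\pa_\vartheta\bar u .
\end{align*}
These expressions contain at most two derivatives of $\varphi$. While $|\varphi[t]|_0$ is bounded, the Sobolev product and Moser estimates give
\begin{equation}\label{src}
\begin{aligned}
\|\jx^dL\varphi\|_{H^{\alpha-1/2+r}}&\lesssim|\varphi[t]|_r+\|\bar u\|,\\
\|\jx^dL\pa_\vartheta\varphi\|_{H^{\alpha-1/2+r}}&\lesssim(1+|\varphi[t]|_r)\,\|\pa_\vartheta\bar u[t]\|_\cY .
\end{aligned}
\end{equation}

Let $N_r^*$ be the sum of $N_r$ and of its analogue with the weight $\jx^d$. Apply Proposition \ref{energy} to $v=\varphi$ and $v=\pa_a\varphi$, with and without the weight. As long as $u\in\cK$ and $N_0^*\le M$, we get
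\[
N_r^*\le C_0|\varphi[0]|_r+C(M)T^\epsilon\big(N_r^*+\|\bar u\|\big).
\]
Choose $M$ large in terms of $C_0$ and $R$, and then $T$ small. The case $r=0$ improves the assumption to $N_0^*\le M/2$. Also $\|u(t)-u(0)\|_{L^\infty}\lesssim t^\alpha$, by interpolation between the bounds on $u$ and $\pa_tu$, so $u$ stays in the interior of $\cK$. By continuity in the length of the time interval, both assumptions hold up to time $T$. Consequently
\begin{equation}\label{tame}
\sup_t|\varphi[t]|_r\lesssim|\varphi[0]|_r+\|\bar u\|\qquad(r=r_s,\ r_s+1,\ r_*).
\end{equation}
In particular the smooth solution exists on $[0,T]$.

Next, join two nearby smooth data by a segment with parameter $\vartheta$. Apply Proposition \ref{energy} and (\ref{src}) to $v=\pa_\vartheta\varphi$, with $r=0$ and $r=r_s$. This gives
\begin{equation}\label{diff}
\sup_t|(\varphi-\varphi')[t]|_{r_s-1}\lesssim|(\varphi-\varphi')[0]|_{r_s-1}+\|(\bar u-\bar u')[0]\|_\cY .
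\end{equation}

\smallskip\noindent{\bf Convergence and continuity.}
We use frequency envelopes, as in \cite{IT}. Given rough data, keep $\bar u$ fixed, and let $\varphi^j$ solve (\ref{phi}) with the data $\jx^{-d}S_{2^j}\jx^d\varphi[0]$, for $j$ large. Put
\[
c_j=2^{-j/2}+\sum_k2^{-|j-k|/2}\|P_{2^k}\jx^d\varphi[0]\|_{\mathcal H^{r_s+1}} ,
\]
which is square summable. By (\ref{tame}) and (\ref{diff}),
\[
\sup_t|\varphi^j[t]|_{r_s+1}\lesssim2^jc_j,\qquad \sup_t|(\varphi^{j+1}-\varphi^j)[t]|_{r_s-1}\lesssim2^{-j}c_j .
\]
Hence the piece of $\jx^d(\varphi^{j+1}-\varphi^j)[t]$ at frequency $2^k$ has norm $O(2^{-|j-k|}c_j)$ in $\mathcal H^{r_s+1}$. It follows that $\varphi^j$ converges, uniformly in $t$, to a limit $\varphi$ with
\[
\sup_t|(\varphi-\varphi^j)[t]|_{r_s}^2\lesssim\sum_{l\ge j}c_l^2 .
\]
The right side tends to zero uniformly on compact sets of data. Each $\varphi^j$ depends continuously on the data, by interpolation between (\ref{diff}) and (\ref{tame}). Therefore so does $\varphi$.

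For smooth data, (\ref{diff}) identifies the limit with the smooth solution. The product estimates show that $\cN(\bar u+\varphi^j)\to\cN(u)$ in $C([0,T],H^{s-1}_{loc})$, so $u=\bar u+\varphi$ solves (\ref{N}). The bound in $\cY$ follows from (\ref{tame}).
\end{proof}

\section{Proof of the main result}\label{s7}

Given $(\h,\K)$, we prescribe at $t=0$
\begin{gather*}
u^{00}=-1,\qquad u^{0a}=0,\qquad u^{ab}=\h^{ab},\\
\pa_tu^{00}=0,\qquad \pa_tu^{0b}=-\pa_a\h^{ab},\qquad \pa_tu^{ab}=2\K^{ab}.
\end{gather*}
Then (\ref{data}) holds and $\cC=0$ at $t=0$. By Section \ref{s2}, these data depend continuously on $(\h-\e,\K)\in\cY$, and their norm is at most $C\|(\h-\e,\K)\|_\cY$. Let $u$ be the solution given by Theorem \ref{lwp}, and put $\g=u^{-1}$. The regularity, the bound and part (ii) follow from Theorem \ref{lwp} and the algebra properties. It remains to show that $\cC=0$, for then (\ref{red}) reduces to $G=0$.

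The components $G^{0\nu}$ contain no second time derivatives, and the constraints (\ref{constr}) say that they vanish at $t=0$. All terms of (\ref{red}) are continuous in time with values in $H^{s-1}_{loc}$. At $t=0$ the $0\nu$ components of (\ref{red}) therefore read
\[
u^{00}\pa_t\cC^\nu+u^{0\nu}\pa_t\cC^0=0 .
\]
Hence $\cC[0]=0$.

Let $u^j=\bar u+\varphi^j$ be the smooth approximations of Section \ref{s6}, and let $\cC_j$ be the corresponding gauge vectors. The $u^j$ need not satisfy the constraints. They do solve (\ref{red}), so the Bianchi identity gives
\[
\nabla_\mu\big((u^j)^{\mu\sigma}\hat\pa_\sigma\cC_j^\nu+(u^j)^{\nu\sigma}\hat\pa_\sigma\cC_j^\mu\big)=0,
\]
where $\nabla$ is the connection of $u^j$. This is a linear homogeneous system for $\cC_j$, whose symbol is the left side of (\ref{Y}). The coefficient of $\pa_t^2$ is invertible, and the characteristic roots are those of (\ref{damp}). So Remark \ref{damped} applies, uniformly in $j$, and gives
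\[
\sup_t\|\jx^{-2}\cC_j[t]\|_{\mathcal H^0}\lesssim\|\jx^{-2}\cC_j[0]\|_{\mathcal H^0}.
\]
We express $\pa_t\cC_j$ through (\ref{N}) and use the convergence of $\varphi^j$. This shows that the right side tends to $\|\jx^{-2}\cC[0]\|_{\mathcal H^0}=0$. Thus $\cC=0$ on $[0,T]\times\R^3$, and $\g$ satisfies (\ref{gauge}) and (\ref{eve}). \qed

\end{document}
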